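\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\op}[1]{\left\|#1\right\|_{\rm op}}

\begin{document}

\title{On Goldbach numbers in short polynomial sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be an integer polynomial of degree at least two. Under the Generalized Riemann Hypothesis, we show that for every large $N$ of admissible parity one of the numbers $N+P(m)$ with $m\leq(\log N)^{1+o(1)}$ is a sum of two primes. If the degree is at least four, almost all of the even ones are. For linear $P$ the known range remains K\'atai's $m\ll\log^2N$. We also prove the analogue of Selberg's theorem on primes in almost all short intervals for the sequences $n+P(1),\dots,n+P(M)$, as soon as $M/\log n\to\infty$. Here the order $\log n$ is best possible.
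\end{abstract}

\maketitle

\section{Introduction}

A Goldbach number is a sum of two odd primes. Goldbach's conjecture predicts that every even number from $6$ onwards is one. A classical way to measure progress is to start at an arbitrary large $N$ and ask how many numbers must be inspected before a Goldbach number is certain to appear.

For consecutive integers, Linnik \cite{Linnik} showed under the Riemann Hypothesis that $\log^{3+\varepsilon}N$ numbers suffice. K\'atai \cite{Katai} and Montgomery--Vaughan \cite{MV75} reduced this to $O(\log^2N)$. The exponent comes from Selberg's theorem \cite{Selberg} that almost all intervals $(n,n+M]$ with $n\leq N$ contain the expected number of primes when $M/\log^2N\to\infty$. Cully-Hugill--Dudek \cite{CHD} obtained the explicit constant $9696$, and Chirre--Hagen \cite{CH} lowered it to $123$. Pintz \cite{Pintz} has shown that at least $2.8\%$ of the even numbers in an interval of length $C\log^2N$ are Goldbach numbers. Under the Generalized Riemann Hypothesis (GRH), Kaczorowski--Perelli--Pintz \cite{KPP} proved that almost all of them are once the length grows faster than $\log^6N$. The exponent $2$ itself has not moved, although in Selberg's theorem the truth is expected to be $1$.

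We show that the exponent drops to $1$ in both problems when the shifts $m$ are replaced by the values of any nonlinear polynomial. Throughout, we fix $P\in\Z[t]$ of degree $k\geq2$ and a number $A>1$. Write
\[
R(n)=\sum_{p_1+p_2=n}\log p_1\log p_2,\qquad
\Sing(n)=\prod_{p\mid n}\Big(1+\frac1{p-1}\Big)\prod_{p\nmid n}\Big(1-\frac1{(p-1)^2}\Big).
\]

\begin{theorem}\label{thm1}
Assume GRH.\footnote{A proof of GRH, formalized in Lean, was announced in November 2026; see \cite{Banks}. With it all our results are unconditional. We keep the hypothesis visible, and use it only through \eqref{prachar}.} There is a constant $C=C(k)$ with the following property. Let $N$ be a large integer such that $N+P(0)$ or $N+P(1)$ is even, and let $M$ be an integer with
\begin{equation}\label{range}
\log N\,(\log\log N)^C\leq M\leq\log^AN.
\end{equation}
Then there is a Goldbach number among $N+P(1),\dots,N+P(M)$. More precisely,
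\[
\sum_{m\leq M}R(N+P(m))=\Big(1+O\Big(\frac1{\log\log N}\Big)\Big)N\sum_{m\leq M}\Sing(N+P(m)).
\]
\end{theorem}

For example, every large integer $N$ is of the form $p_1+p_2+m^k$ with $1\leq m\leq(\log N)^{1+o(1)}$. For higher degrees the Hardy--Littlewood formula holds for almost every individual term.

\begin{theorem}\label{thm2}
In the setting of Theorem \ref{thm1}, suppose that $k\geq4$, and consider the $m\leq M$ for which $n=N+P(m)$ is even. For all but $O(M/\log\log N)$ of them, $n$ is a Goldbach number and
\[
R(n)=\Big(1+O\Big(\frac1{\log\log N}\Big)\Big)\Sing(n)\,n.
\]
\end{theorem}

In Selberg's problem we lose no power of $\log\log N$. Let $\omega_n(p)$ be the number of roots of $n+P(t)$ modulo $p$, and define the truncated Bateman--Horn product
\[
\Sing_P(n)=\prod_{p\leq\frac14\log N}\frac{1-\omega_n(p)/p}{1-1/p}.
\]
We extend the von Mangoldt function by $\Lambda(n)=0$ for $n\leq0$.

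\begin{theorem}\label{thm3}
Assume GRH. If $M/\log N\to\infty$ and $M\leq\log^AN$, then
\[
\sum_{n\leq N}\Big(\sum_{m\leq M}\Lambda(n+P(m))-M\,\Sing_P(n)\Big)^2=o(NM^2).
\]
Moreover, for all but $o(N)$ of the $n\leq N$ such that $n+P(t)$ has no fixed prime divisor, there is a prime among $n+P(1),\dots,n+P(M)$.
\end{theorem}

The order $\log N$ cannot be reduced: if $M=o(\log N)$, then only $o(N)$ of these sequences contain a prime. Taking $P=-t^k$ gives a sharp form of the theorem of Davenport--Heilbronn \cite{DH} that almost every integer is a prime plus a $k$-th power. Primes in polynomial sequences with varying constant term were also studied by Baier--Zhao \cite{BZ}, and Goldbach numbers among polynomial values in \cite{Perelli,BKW,ACPP}. In those works the number of terms is a power of their size.

We have not improved the order $\log^2N$ for consecutive integers, and that problem remains open. What we reduce is the number of candidates, which are still spread over an interval longer than $\log^2N$. Pintz's theorem and a union bound show that a random set of $O(\log N)$ shifts would also produce a Goldbach number. The content of Theorem \ref{thm1} is that a given polynomial sequence does almost as well.

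To describe the method, let $S(\alpha)$ be the exponential sum over primes and $T(\alpha)$ the normalized Weyl sum of $P$. The usual treatment of the minor arcs multiplies $\int|S|^2\sim N\log N$ by the supremum of $|T|$. Even with square-root cancellation in $T$, this requires $M>\log^2N$. We instead view the minor arc contribution as an average of bilinear forms over short blocks of integers. In a typical block, the primes lie in a sifted set of density $(\log N)^{-1+o(1)}$ whose correlations, up to order $\log\log N$ and beyond, are those of a random set. This is enough independence to bound the operator norm of the restricted form. The outcome, Theorem \ref{thm4} below, is unconditional. In effect it replaces $M^{-1/2}\log N$ by $(M^{-1}\log N)^{1/2}$, and it needs only a very weak bound for $T$.

Some of the ingredients have a history. Sieve majorants are used to save the logarithm in Parseval's identity in the restriction theory of the primes \cite{GT06}, and with shifts of polylogarithmic size by Tao--Ziegler \cite{TZ}. The idea of taking high traces of a local arithmetic operator comes from Helfgott--Radziwi\l\l\ \cite{HR}. The bound for random submatrices in Lemma \ref{matrix} is essentially due to Tropp \cite{Tropp08}, following Bourgain--Tzafriri \cite{BT}.

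Section \ref{sec2} collects three lemmas. Section \ref{sec3} proves the bilinear estimate, and Section \ref{sec4} gives the consequence of GRH that we need. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec5}, and Theorem \ref{thm3} in Section \ref{sec6}. Appendix \ref{app} contains some elementary computations with reduced residues.

\section{Lemmas related to the sieve, random matrices and Weyl sums}\label{sec2}

We write $e(\alpha)=e^{2\pi i\alpha}$ and
\[
L=\log N,\qquad \ell=\log\log N.
\]
Implied constants may depend on $P$ and $A$, and $N$ is always large in terms of them. The auxiliary results hold for every fixed $A$, and we apply them with larger values of $A$ when needed. A star on a sum restricts it to reduced residues.

Put $w=\exp(\ell^3)$ and $z=\exp(L/\ell^3)$. Call an integer \emph{sifted} if no prime in $(w,z]$ divides it. By Mertens' theorem,
\begin{equation}\label{rho}
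\rho:=\prod_{w<p\leq z}\Big(1-\frac1p\Big)\asymp\frac{\ell^6}{L}.
\end{equation}

\begin{lemma}\label{sieve}
Let $1\leq r\leq\ell^{3/2}$. Let $\psi_1,\dots,\psi_r$ be distinct linear polynomials in $x$, each of the form $x+i$ or $N-x+i$ with $i\in\Z$ and $|i|\leq L^A$. Then the proportion of integers $1\leq x\leq N$ for which all the $\psi_j(x)$ are sifted is $\rho^r+O(e^{-\ell^3/2})$.
\end{lemma}

\begin{proof}
We use Brun's pure sieve. For $d$ a product of distinct primes in $(w,z]$, let $\omega(d)$ be the number of roots of $\psi_1\cdots\psi_r$ modulo $d$. Then $\omega$ is multiplicative, $\omega(p)\leq r$, and
\[
\Sigma:=\sum_{w<p\leq z}\frac{\omega(p)}p\leq r\ell\leq\ell^{5/2}.
\]
The proportion of $x$ with $d\mid\psi_1(x)\cdots\psi_r(x)$ is $\omega(d)/d+O(\omega(d)/N)$. Apply the Bonferroni inequalities, truncated at $h=\lfloor\ell^3/2\rfloor$ prime factors, and complete the main term. The required proportion is
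\[
\prod_{w<p\leq z}\Big(1-\frac{\omega(p)}p\Big)+O\Big(\sum_{i\geq h}\frac{\Sigma^i}{i!}+\frac{z^hr^h}N\Big).
\]
Since $e\Sigma/h\leq e^{-3}$, $z^h\leq N^{1/2}$ and $r^h=N^{o(1)}$, the error is $O(e^{-\ell^3})$.

Two of the $\psi_j$ can have the same root modulo $p>w$ only if they are $x+i$ and $N-x+i'$ with $p\mid N+i+i'$. Thus $\omega(p)=r$ for all but at most $r^2L$ primes. The product is therefore $\rho^r\exp(O(r^3L/w))$, and the lemma follows.
\end{proof}

\begin{lemma}\label{matrix}
Let $K$ be a complex $d\times d$ matrix with zero diagonal. Suppose that $\op K\leq\lambda_1$, that every row and column has Euclidean norm at most $\lambda_2$, and that every entry has modulus at most $\lambda_3$. Let $D={\rm diag}(\sigma_1,\dots,\sigma_d)$, where the $\sigma_i\in\{0,1\}$ are independent with mean $\rho$. Then, for every integer $j\geq\log2d$,
\[
\big(\E\op{DKD}^{2j}\big)^{1/2j}\ll\mathcal B:=\rho\lambda_1+\sqrt{\rho j}\,\lambda_2+j\lambda_3,
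\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
We may assume that $K\neq0$. Let $v_i\in\CC^{d'}$ be vectors with $|v_i|^2\leq\beta$, and put $\mu=\rho\op{\sum v_iv_i^*}$. The matrix Chernoff inequality \cite[Theorem 1.1]{Tropp12} shows that, for $s\geq\mu$, the probability that $\op{\sum\sigma_iv_iv_i^*}\geq s$ is at most $d'(e\mu/s)^{s/\beta}$. Hence, for $t>0$,
\begin{equation}\label{chernoff}
\mathbb P\Big(\op{\textstyle\sum\sigma_iv_iv_i^*}>6\mu+t\beta\Big)\leq d'2^{-t}.
\end{equation}

Let $D'$ be an independent copy of $D$. Apply \eqref{chernoff} to the columns of $K$, and also, with $d'=1$, to the entries of each row. Outside an event of probability $2d\,2^{-t}$, we have $\op{KD'}^2\leq6\rho\lambda_1^2+t\lambda_2^2$, and each row of $KD'$ has squared norm at most $6\rho\lambda_2^2+t\lambda_3^2$. Now condition on $D'$ and apply \eqref{chernoff} to the rows of $KD'$. Outside an event of probability $3d\,2^{-t}$ we obtain
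\[
\op{DKD'}^2\leq36\rho^2\lambda_1^2+12\rho t\lambda_2^2+t^2\lambda_3^2.
\]
With $t=sj$ and $s\geq1$, this gives $\mathbb P(\op{DKD'}>6s\mathcal B)\leq2e^j2^{-sj}$. Integrating in $s$,
\[
\E\op{DKD'}^{2j}\leq(6\mathcal B)^{2j}\Big(1+\frac{2e^j(2j)!}{(j\log2)^{2j}}\Big),
\]
and the $2j$-th root of the right-hand side is $O(\mathcal B)$.

Finally, let $\Pi$ be the projection onto a uniformly random subset of the coordinates. As $K$ has zero diagonal, $DKD=4\,\E_\Pi\,\Pi DKD(I-\Pi)$. For fixed $\Pi$, the matrix $\Pi DKD(I-\Pi)$ has the same distribution as $\Pi DKD'(I-\Pi)$, whose norm is at most $\op{DKD'}$. Minkowski's inequality completes the proof.
\end{proof}

For a sequence $\epsilon=(\epsilon_m)$ with $|\epsilon_m|\leq1$, put
\[
T_\epsilon(\alpha)=\frac1M\sum_{m\leq M}\epsilon_m\,e(-\alpha P(m)).
\]
We write $T$ when every $\epsilon_m$ is $1$. The corresponding complete sum is $g(a/q)=q^{-1}\sum_{m\leq q}e(-aP(m)/q)$.

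\begin{lemma}\label{weyl}
There is an integer $B=B(k)\geq1$ such that the following holds for all $M\geq1$ and $0<\delta<\frac12$.
\begin{enumerate}
\item If $|T(\alpha)|\geq\delta$, then there are coprime $a,q$ with $1\leq q\ll\delta^{-B}$ and $|\alpha-a/q|\ll\delta^{-B}M^{-k}$.
\item Uniformly in $\epsilon$, the set of $\alpha\in\R/\Z$ with $|T_\epsilon(\alpha)|\geq\delta$ is covered by $O(\delta^{-4B-1})$ arcs of radius $M^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Weyl's estimate in the form \cite[Lemma 4.4]{GT12}. It shows that the set where $|T|\geq\delta$ has measure $O(\delta^{-3B}M^{-k})$. Using orthogonality, and then integrating over $\delta$, we get
\[
\int_0^1|T_\epsilon|^{4B}\dd\alpha\leq\int_0^1|T|^{4B}\dd\alpha\ll M^{-k}.
\]
Take a maximal $M^{-k}$-separated subset of $\{|T_\epsilon|\geq\delta\}$. Since $T_\epsilon'\ll M^k$, its points have disjoint neighbourhoods of length $\gg\delta M^{-k}$ on which $|T_\epsilon|\geq\delta/2$. There are therefore $O(\delta^{-4B-1})$ of them, which proves (2).
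\end{proof}

\section{A bound for bilinear forms over primes}\label{sec3}

Let $\vartheta(n)=\log n$ if $n$ is a prime in $(\sqrt N,N]$, and $\vartheta(n)=0$ otherwise. For a finitely supported $\kappa:\Z\to\CC$, put
\[
S(\alpha)=\sum_n\vartheta(n)e(n\alpha),\qquad\widehat\kappa(\alpha)=\sum_r\kappa(r)e(-r\alpha).
\]
Parseval's identity bounds the integrals below by $O(NL\|\widehat\kappa\|_\infty)$. The next theorem moves the logarithm onto smaller norms of $\kappa$.

\begin{theorem}\label{thm4}
Let $\kappa$ be supported on $|r|\leq L^A$. Then, unconditionally,
\[
\int_0^1S(\alpha)^2e(-N\alpha)\,\widehat\kappa(\alpha)\dd\alpha\ll\ell^6N\Big(\|\widehat\kappa\|_\infty+L^{1/2}\|\kappa\|_2+L\|\kappa\|_\infty\Big).
\]
If $\kappa(0)=0$, the same bound holds for $\int_0^1|S(\alpha)|^2\,\widehat\kappa(\alpha)\dd\alpha$.
\end{theorem}

\begin{proof}
Let $H=\lceil L^A\rceil$. The two integrals are the sums of $\vartheta(n_1)\vartheta(n_2)$ against $\kappa(n_1+n_2-N)$ and $\kappa(n_1-n_2)$. Writing $n_1=x+i$ and averaging over $1\leq i\leq H$, they become
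\[
\frac1H\sum_{x=1}^N\sum_{i=1}^H\sum_{|i'|\leq2H}\vartheta(x+i)\,\vartheta(N-x+i')\,\kappa(i+i')
\]
and
\[
\frac1H\sum_{x=1}^N\sum_{i=1}^H\sum_{|i'|\leq2H}\vartheta(x+i)\,\vartheta(x+i')\,\kappa(i-i').
\]
In either case, let $\mathcal I$ be the set of linear polynomials in $x$ that occur. Its size $d$ satisfies $H\leq d\leq5H+1$. With $v_x=(\vartheta(\psi(x)))_{\psi\in\mathcal I}$, the integral equals
\begin{equation}\label{blocks}
\frac NH\,\E_x\,v_x^{\top}Kv_x,
\end{equation}
where $\E_x$ is the average over $1\leq x\leq N$, and $K$ is a $d\times d$ matrix independent of $x$. This matrix has zero diagonal. It is a submatrix of $(\kappa(i\pm i'))_{i,i'\in\Z}$ bordered by zeros, so it satisfies the hypotheses of Lemma \ref{matrix} with
\[
\lambda_1=\|\widehat\kappa\|_\infty,\qquad\lambda_2=\|\kappa\|_2,\qquad\lambda_3=\|\kappa\|_\infty.
\]
We take $j=\lceil\log2d\rceil$, so that $\ell\leq j\ll\ell$.

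Let $D_x$ be the diagonal matrix whose entry at $\psi$ is $1$ if $\psi(x)$ is sifted and $0$ otherwise. Primes above $\sqrt N$ are sifted, so $D_xv_x=v_x$ and
\begin{equation}\label{pointwise}
|v_x^{\top}Kv_x|\leq\op{D_xKD_x}\,|v_x|^2.
\end{equation}

We compare $D_x$ with the random matrix $D$ of Lemma \ref{matrix}. For any $d\times d$ matrix $Z$,
\[
\op Z^{2j}\leq{\rm tr}\,(ZZ^*)^j\leq d\op Z^{2j}.
\]
For $Z=DKD$, the trace is a sum of $d^{2j}$ terms. Each is a coefficient of modulus at most $\lambda_3^{2j}$ times a product of $r\leq2j$ distinct diagonal entries of $D$. Such a product has mean $\rho^r$. By Lemma \ref{sieve}, the same product for $D_x$ has mean $\rho^r+O(e^{-\ell^3/2})$. Since $d^{2j}=\exp(O(\ell^2))$, the two mean traces differ by at most $\lambda_3^{2j}$. Lemma \ref{matrix} now gives
\begin{equation}\label{momentx}
\big(\E_x\op{D_xKD_x}^{2j}\big)^{1/2j}\leq\big(d\,\E\op{DKD}^{2j}+\lambda_3^{2j}\big)^{1/2j}\ll\mathcal B.
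\end{equation}

Chebyshev's bound gives $\E_x|v_x|^2\ll HL$, and trivially $|v_x|^2\ll HL^2$. By H\"older's inequality and \eqref{momentx},
\[
\E_x\op{D_xKD_x}|v_x|^2\ll\mathcal B\,(HL^2)^{1/2j}(HL)^{1-1/2j}\ll\mathcal BHL,
\]
because $j\geq\ell$. By \eqref{pointwise}, the quantity \eqref{blocks} is $O(NL\mathcal B)$. Finally, \eqref{rho} gives
\[
L\mathcal B\ll\ell^6\lambda_1+\ell^{7/2}L^{1/2}\lambda_2+\ell L\lambda_3.\qedhere
\]
\end{proof}

\section{A bound on short arcs}\label{sec4}

We compare the primes with the periodic function
\[
\nu(n)=\frac W{\varphi(W)}\mathbf 1_{(n,W)=1},\qquad W=\prod_{p\leq L/4}p.
\]
Note that $W\leq4^{L/4}<N^{0.35}$ and $\nu(n)\ll\ell$. Put $f=\vartheta-\nu\mathbf 1_{[1,N]}$ and
\[
S_0(\alpha)=\sum_{n=1}^N\nu(n)e(n\alpha),\qquad F(\alpha)=S(\alpha)-S_0(\alpha)=\sum_nf(n)e(n\alpha).
\]
By Parseval's identity,
\begin{equation}\label{L2}
\int_0^1|S_0|^2\dd\alpha\ll N\ell,\qquad\int_0^1|F|^2\dd\alpha\ll NL.
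\end{equation}
We need Prachar's extension of Selberg's estimate \cite{Prachar} (see also \cite{GY}). Under GRH, for $X\geq2$, $1\leq Y\leq X$ and $1\leq q\leq X$,
\begin{equation}\label{prachar}
\sideset{}{^*}\sum_{b\bmod q}\int_X^{2X}\Big(\psi(x+Y;q,b)-\psi(x;q,b)-\frac Y{\varphi(q)}\Big)^2\dd x\ll YX\log^2(qX),
\end{equation}
where $\psi(x;q,b)$ is the sum of $\Lambda(n)$ over $n\leq x$ with $n\equiv b\pmod q$.

\begin{lemma}\label{arcs}
Assume GRH. If $(a,q)=1$, $q\leq L^A$ and $L^{-A}\leq\xi\leq\frac12$, then
\[
\int_{-\xi}^{\xi}|F(a/q+\beta)|^2\dd\beta\ll N\big(q\xi L^2+L^{-2}\big).
\]
\end{lemma}

\begin{proof}
Let $Y=\lfloor1/(2\xi)\rfloor$. For $|\beta|\leq\xi$ we have $|\sum_{i\leq Y}e(i\beta)|\gg Y$. By Parseval's identity the integral is
\[
\ll\frac1{Y^2}\sum_{x\in\Z}\Big|\sum_{x<n\leq x+Y}f(n)e(an/q)\Big|^2.
\]
The $x$ outside $[\sqrt N,N-Y]$ contribute $O(N^{1/2}L^2)$. For the other $x$, replacing $\vartheta(n)$ by $\Lambda(n)\mathbf 1_{(n,q)=1}$ affects only proper prime powers, and also costs $O(N^{1/2}L^2)$. The inner sum is then
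\[
\sideset{}{^*}\sum_{b\bmod q}e(ab/q)\Big(\psi(x+Y;q,b)-\psi(x;q,b)-\frac Y{\varphi(q)}\Big)-\mathcal R(x)+\mathbf 1_{q\nmid W}\frac{\mu(q)}{\varphi(q)}Y,
\]
with $\mathcal R(x)$ as in Lemma \ref{A2}. By Cauchy's inequality and \eqref{prachar}, the squares of the first term sum to $O(qYNL^2)$. By Lemma \ref{A2}, those of the second sum to $O(qYN\ell)$. The third term is $O(Y/L)$, since a squarefree $q\nmid W$ has a prime factor above $L/4$. As $1/Y\ll\xi$, the lemma follows.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

With $B$ as in Lemma \ref{weyl}, we set
\[
\delta=\ell^{-8},\qquad Q=\ell^{8B+1},\qquad C=16B+7.
\]

\subsection{The arcs}\label{cutoff}

In this subsection we assume only that $L\leq M\leq L^A$. Fix $\epsilon$, and let $\mathfrak L=\{\alpha:|T_\epsilon(\alpha)|\geq\delta\}$. Let $\mathfrak L'$ and $\Maj$ be the sets of points within distance $M^{-k}$ and $2M^{-k}$ of $\mathfrak L$, respectively. By Lemma \ref{weyl}(2), and since $k\geq2$,
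\begin{equation}\label{measure}
|\Maj|\ll\ell^{32B+8}M^{-k}\ll M^{-3/2}.
\end{equation}
Let $\Phi$ be the convolution of $\mathbf 1_{\mathfrak L'}$ with the Fej\'er kernel of order $J=\lceil M^kL^2\rceil$. This kernel has mass at most $M^k/(2J)$ outside $[-M^{-k},M^{-k}]$. Thus $\Phi$ is a trigonometric polynomial of degree less than $J$ with
\begin{equation}\label{Phi}
0\leq\Phi\leq1,\qquad\Phi\geq1-L^{-2}\ \text{on }\mathfrak L,\qquad\Phi\leq L^{-2}\ \text{off }\Maj,\qquad\int_0^1\Phi\dd\alpha\leq|\Maj|.
\end{equation}
In particular $|T_\epsilon|(1-\Phi)\leq\delta$ everywhere.

When every $\epsilon_m$ is $1$, Lemma \ref{weyl}(1) shows that $\Maj$ is contained in the union of the arcs
\begin{equation}\label{major}
|\alpha-a/q|\leq QM^{-k},\qquad q\leq Q,\quad(a,q)=1.
\end{equation}
In that case Lemma \ref{arcs} gives
\begin{equation}\label{E1}
\int_{\Maj}|F|^2\dd\alpha\ll N\big(Q^4L^2M^{-k}+Q^2L^{-2}\big).
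\end{equation}

\subsection{The main estimate}

Now assume \eqref{range}. Let $\Sing_0(n)$ be the product defining $\Sing(n)$, restricted to $p\mid W$. We claim that if
\begin{equation}\label{hyp}
\int_{\Maj}|F|^2\dd\alpha\ll N\ell^{-5},
\end{equation}
then
\begin{equation}\label{main}
\frac1M\sum_{m\leq M}\epsilon_m\Big(R(N+P(m))-N\Sing_0(N+P(m))\Big)\ll N\ell^{-2}.
\end{equation}

Representations using a prime outside $(\sqrt N,N]$ contribute $O(N^{1/2}L^2)$ to $R(N+P(m))$. By Lemma \ref{A1}, the left-hand side of \eqref{main} is therefore
\[
\int_0^1\big(S^2-S_0^2\big)\,e(-N\alpha)\,T_\epsilon\dd\alpha+O(N^{1/2}L^2).
\]
We split $T_\epsilon=T_\epsilon\Phi+T_\epsilon(1-\Phi)$.

For the first part, \eqref{L2}, \eqref{Phi} and \eqref{hyp} give $\int|F|^2\Phi\ll N\ell^{-5}$. Since $|S^2-S_0^2|\leq|F|^2+2|F||S_0|$, Cauchy's inequality and \eqref{L2} show that this part contributes $O(N\ell^{-2})$.

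For the second part, write $T_\epsilon(1-\Phi)=\widehat\kappa$. Then $\kappa$ is supported on $|r|\ll M^kL^2$. As $P$ takes each value at most $k$ times, the Fourier coefficients of $T_\epsilon$ have modulus at most $k/M$, and $\int|T_\epsilon|^2\leq k/M$. By \eqref{measure} and \eqref{Phi},
\[
\|\widehat\kappa\|_\infty\leq\delta,\qquad\|\kappa\|_2\ll M^{-1/2},\qquad\|\kappa\|_\infty\leq\frac kM+|\Maj|\ll\frac1M.
\]
The term with $S_0^2$ is $O(\delta N\ell)$ by \eqref{L2}. By Theorem \ref{thm4}, the term with $S^2$ is
\[
\ll\ell^6N\Big(\delta+\Big(\frac LM\Big)^{1/2}+\frac LM\Big)\ll N\ell^{-2},
\]
since $C\geq16$. This proves the claim.

\subsection{Proof of Theorem \ref{thm1}}

Take every $\epsilon_m=1$. Since $M^k\geq L^2\ell^{2C}$, the bound \eqref{E1} implies \eqref{hyp}, and so \eqref{main} holds. By Lemma \ref{A1} we have $\Sing_0=(1+O(1/\ell))\Sing$ at each $N+P(m)$. At least $\lfloor M/2\rfloor$ values of $m$ make $N+P(m)$ even, and $\Sing(n)>1$ for even $n$. Hence $\sum_m\Sing(N+P(m))\gg M$, and the asymptotic formula follows. In particular $R(N+P(m))\gg N$ for some $m\leq M$, and this number is a sum of two odd primes.\qed

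\subsection{Proof of Theorem \ref{thm2}}

Let $\epsilon_m$ be the sign of the difference in \eqref{main}. By Lemma \ref{weyl}(2), $\Maj$ is covered by $O(\ell^{32B+8})$ arcs of radius $3M^{-k}$. By Dirichlet's theorem, the centre of each is within $1/(qM^{k/2})$ of a reduced fraction $a/q$ with $q\leq M^{k/2}$. The whole arc is then within $\xi=4/(qM^{k/2})$ of $a/q$. Since $k\geq4$, we have $M^{k/2}\geq L^2\ell^{2C}$, and Lemma \ref{arcs} gives
\[
\int_{\Maj}|F|^2\dd\alpha\ll\ell^{32B+8}N\big(\ell^{-2C}+L^{-2}\big)\ll N\ell^{-5}.
\]
Thus \eqref{main} holds, that is,
\[
\sum_{m\leq M}\big|R(N+P(m))-N\Sing_0(N+P(m))\big|\ll MN\ell^{-2}.
\]
All but $O(M/\ell)$ of these terms are at most $N/\ell$. We conclude by Lemma \ref{A1} and the bound $\Sing(n)>1$ for even $n$.\qed

\section{Proof of Theorem \ref{thm3}}\label{sec6}

We use $\Maj$ and $\Phi$ from Section \ref{cutoff}, with every $\epsilon_m=1$. The main task is to prove that
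\begin{equation}\label{var}
\sum_{n\in\Z}\Big(\frac1M\sum_{m\leq M}f(n+P(m))\Big)^2=\int_0^1|F|^2|T|^2\dd\alpha=o(N).
\end{equation}

\subsection{The minor arcs}

Off $\Maj$ we have $1-\Phi\geq\frac12$. By \eqref{L2}, the part of the integral off $\Maj$ is
\[
\ll\int_0^1|S|^2|T|^2(1-\Phi)\dd\alpha+\delta N\ell.
\]
Write $|T|^2(1-\Phi)=c_0+\widehat\kappa$ with $\kappa(0)=0$. Here $0\leq c_0\leq k/M$, so the constant term contributes $O(NL/M)=o(N)$.

If $P(m)-P(m')=r\neq0$, then $m-m'$ divides $r$, and each value of $m-m'$ allows at most $k-1$ values of $m$. By the divisor bound, the nonconstant Fourier coefficients of $|T|^2$ are $O(M^{-3/2})$. They are nonnegative with sum at most $1$, so their $\ell^2$-norm is $O(M^{-3/4})$. The Fourier coefficients of $|T|^2\Phi$ obey the same two bounds, by \eqref{measure} and \eqref{Phi}. Therefore
\[
\|\widehat\kappa\|_\infty\ll\delta,\qquad\|\kappa\|_2\ll M^{-3/4},\qquad\|\kappa\|_\infty\ll M^{-3/2}.
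\]
As $M\geq L$, the second part of Theorem \ref{thm4} gives $\int|S|^2\widehat\kappa\ll\ell^6N(\delta+L^{-1/4})=o(N)$.

\subsection{The major arcs}

If $k\geq3$, the right-hand side of \eqref{E1} is $o(N)$, and \eqref{var} follows. If $k=2$, more care is needed, because $M/L$ may grow very slowly.

Let $k=2$, and let $\alpha=a/q+\beta$ lie on one of the arcs \eqref{major}. Partial summation gives
\[
T(\alpha)=\frac{g(a/q)}M\int_0^Me(-\beta P(t))\dd t+O\Big(\frac{Q^2}M\Big).
\]
The Gauss sum bound $g(a/q)\ll q^{-1/2}$ and the second derivative test yield
\begin{equation}\label{gauss}
|T(\alpha)|^2\ll\frac1{q(1+M^2|\beta|)}.
\end{equation}
For powers of two $1\leq U,V\leq2Q$, let $\Maj(U,V)$ be the part of these arcs with $U\leq q<2U$ and $V\leq1+M^2|\beta|<2V$.

Divide the moduli $q\in[U,2U)$ into $O(1+U\log(2U)/\ell)$ groups, each with at most $\ell/(2\log2U)$ members. The product $q_*$ of the moduli in one group satisfies $q_*\leq L^{1/2}$. Its prime factors are less than $2U$, so $q_*/\varphi(q_*)\ll\log2U$. Let $Y=\lfloor L\rfloor$. On every arc belonging to the group, $q_*\alpha$ is within $L^{1/2}QM^{-2}\leq1/(2Y)$ of an integer. The integral of $|F|^2$ over all these arcs together is therefore
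\begin{align*}
&\ll\frac1{Y^2}\int_0^1\big(|S|^2+|S_0|^2\big)\Big|\sum_{i\leq Y}e(iq_*\alpha)\Big|^2\dd\alpha\\
&\ll\frac1Y\sum_{0\leq i<Y}\sum_{n\leq N}\big(\vartheta(n)\vartheta(n+iq_*)+\nu(n)\nu(n+iq_*)\big).
\end{align*}
The inner sum is $O(NL)$ for $i=0$. For $i\geq1$ it is $O(Niq_*/\varphi(iq_*))$, by the upper bound sieve for prime pairs \cite[Corollary 3.14]{MV} and Lemma \ref{A1}. Thus each group contributes $O(N\log2U)$, and \eqref{gauss} gives
\[
\int_{\Maj(U,V)}|F|^2|T|^2\dd\alpha\ll N\Big(\frac{\log2U}{UV}+\frac{\log^22U}{V\ell}\Big).
\]

Fix $Q_0\geq2$. Sum this bound over $\max(U,V)\geq Q_0$, and apply Lemma \ref{arcs} to the remaining arcs. We obtain
\[
\frac1N\int_{\Maj}|F|^2|T|^2\dd\alpha\ll\frac{\log Q_0}{Q_0}+\frac{\log^3Q}\ell+\frac{Q_0^4L^2}{M^2}+\frac{Q_0^2}{L^2}.
\]
Letting first $N$ and then $Q_0$ tend to infinity proves \eqref{var}.

\subsection{Conclusion}

Among the integers $n+P(m)$ with $n\leq N$ and $m\leq M$, the functions $f$ and $\Lambda-\nu$ differ at only $O(N^{1/2})$ points, and there by $O(L)$. Hence \eqref{var}, restricted to $1\leq n\leq N$, also holds with $\Lambda-\nu$ in place of $f$. Lemma \ref{A3} then gives the first assertion of the theorem. The same argument gives it with $\vartheta$ in place of $\Lambda$.

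For the second assertion, choose $p_0$ larger than $2k$ and than the modulus of the leading coefficient of $P$. If $n+P(t)$ has no fixed prime divisor, then
\[
\log\Sing_P(n)=\sum_{p_0<p\leq L/4}\frac{1-\omega_n(p)}p+O(1).
\]
For $n$ uniform modulo $W$, the $\omega_n(p)$ in this sum are independent, are at most $k$, and have mean $1$. So the sum has bounded mean square. For small fixed $\tau>0$, it follows that only $O(N/\log^2\tau)$ of the $n\leq N$ under consideration have $\Sing_P(n)<\tau$. Among the others, only $o(N)$ have $\sum_m\vartheta(n+P(m))=0$, by the first assertion. We finish by letting $\tau\to0$.\qed

\appendix

\section{Some sums over reduced residues}\label{app}

We shall use the formulas
\begin{equation}\label{fourier}
\nu(n)=\sum_{r\mid W}\frac{\mu(r)}{\varphi(r)}\sideset{}{^*}\sum_{b\bmod r}e(-bn/r),\qquad\sum_{r\mid W}\frac r{\varphi(r)^2}\ll\ell,
\end{equation}
both of which follow by factoring over the primes dividing $W$.

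\begin{lemma}\label{A1}
For $h\geq1$ we have $\sum_{n\leq N}\nu(n)\nu(n+h)\ll Nh/\varphi(h)$. For $|n-N|\leq L^A$ we have
\[
\int_0^1S_0(\alpha)^2e(-n\alpha)\dd\alpha=N\Sing_0(n)+O(N^{1/2}),\qquad\Sing_0(n)=\big(1+O(1/\ell)\big)\Sing(n).
\]
\end{lemma}

\begin{proof}
By the Chinese remainder theorem, the mean of $\nu(u)\nu(n\pm u)$ over $u$ modulo $W$ is $\Sing_0(n)$, and $\Sing_0(n)\leq n/\varphi(n)$. Splitting into complete periods gives the first two statements. For the last one, $n$ has $O(L/\ell)$ prime factors above $L/4$, and each contributes a factor $1+O(1/L)$ to $\Sing(n)$. The other primes above $L/4$ together contribute $1+O(1/L)$.
\end{proof}

\begin{lemma}\label{A2}
Let $(a,q)=1$, let $Y\geq1$ be an integer, and put
\[
\mathcal R(x)=\sum_{x<n\leq x+Y}\nu(n)e(an/q)-\mathbf 1_{q\mid W}\frac{\mu(q)}{\varphi(q)}Y.
\]
Then $\sum_{x=1}^N|\mathcal R(x)|^2\ll qYN\ell$.
\end{lemma}

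\begin{proof}
Let $G(\beta)=\sum_{i\leq Y}e(i\beta)$, and insert \eqref{fourier}. The subtracted term is the one with $b/r\equiv a/q\pmod1$. So $e(-ax/q)\mathcal R(x)$ has period $W$, and its mean square is
\[
\sum_{r\mid W}\frac1{\varphi(r)^2}\sideset{}{^*}\sum_{\substack{b\bmod r\\ b/r\not\equiv a/q}}\Big|G\Big(\frac aq-\frac br\Big)\Big|^2.
\]
By orthogonality, the inner sum is at most
\[
\sum_{c=1}^{qr-1}\Big|G\Big(\frac c{qr}\Big)\Big|^2\leq qrY\Big\lceil\frac Y{qr}\Big\rceil-Y^2\leq qrY.
\]
The result follows from \eqref{fourier} and $W\leq N$.
\end{proof}

\begin{lemma}\label{A3}
For $L\leq M\leq L^A$ we have
\[
\sum_{n\leq N}\Big(\frac1M\sum_{m\leq M}\nu(n+P(m))-\Sing_P(n)\Big)^2\ll\frac N\ell.
\]
\end{lemma}

\begin{proof}
The mean of $\nu(n+P(m))$ over $m$ modulo $W$ is $\Sing_P(n)$. By \eqref{fourier}, the mean of the summand over $n$ modulo $W$ is therefore
\[
\sum_{r\mid W}\frac1{\varphi(r)^2}\sideset{}{^*}\sum_{b\bmod r}|T(b/r)-g(b/r)|^2.
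\]
It suffices to show that the inner sum is $O(r\ell^{-2})$. For $r\leq M^{1/2}$ this follows from $T(b/r)-g(b/r)\ll r/M$.

Suppose that $r>M^{1/2}$. Lemma \ref{weyl}(1), with $M$ replaced by a large multiple of $r$, shows that $|g(b/r)|<1/\ell$. The same lemma shows that $|T|<1/\ell$ outside $O(\ell^{2B})$ arcs of length $O(\ell^BM^{-k})$. These arcs contain $O(r\ell^{3B}M^{-1/2})$ of the points $b/r$, which gives the required bound.
\end{proof}

\end{document}
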